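\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Mx}{\mathcal M}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\V}{\mathsf V}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inn}{int}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title[Non-existence under singular forcing]{Non-existence of very weak solutions for non-Newtonian fluids and monotone elliptic systems}
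\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that monotonicity does not imply solvability below the duality exponent. For every $q<2$ we construct a steady non-Newtonian Stokes system, with a smooth, autonomous, uniformly convex potential of quadratic growth, which for a generic forcing in $W^{-1,q}$ has no distributional solution on any open set. In dimensions $n\ge3$ the same holds for body forces in $L^m$, for every $1\le m<2n/(n+2)$, and no non-zero point force admits a solution. Both exponents are optimal. We also construct unsolvable elliptic systems with $p$-growth, $3/2\le p\le n$. In particular, the Boccardo--Gallou\"et theorem on measure data fails for systems for every $p\in(2-1/n,n)$. The main tool for fluids is a Liouville theorem for homogeneous strains and stresses with values in dual cones.
\end{abstract}
\maketitle

\section{Introduction}
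In an open set $\Omega\subset\R^n$, $n\ge2$, we study the steady nonlinear Stokes system
\begin{equation}\label{stokes}
-\dv\Sc(\e(v))+\nabla\pi=g,\qquad \dv v=0,
\end{equation}
where $v:\Omega\to\R^n$ is the velocity, $\e(v)$ its symmetric gradient, $\pi$ the pressure and $g$ the forcing. We also study the elliptic system
\begin{equation}\label{system}
-\dv\Sc(\nabla v)=g.
\end{equation}
If $\Sc$ is monotone and coercive with $p$-growth, the theory of monotone operators solves both problems for $g\in W^{-1,p'}$. This covers $g=-\dv f$ with $f\in L^{p'}$ and, for $p<n$, body forces $g\in L^{(p^*)'}$. The basic question about very weak solutions is whether they exist for rougher $g$, for instance for an integrable force or a point force.

We prove that in general they do not, at any exponent below the duality one, even if $\Sc$ is smooth, variational and independent of $x$. The obstruction is local, and it excludes every distributional solution.

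\subsection{Context and main novelties}
For a scalar equation with $p>2-1/n$, Boccardo \& Gallou\"et \cite{BG} proved solvability for every finite measure $g$. Their proof truncates the solution, and its known extensions to systems need further structure. Dolzmann, Hungerb\"uhler \& M\"uller \cite{DHM} and Zhou \cite{Zh} impose angle or sign conditions, and Kuusi \& Mingione \cite{KM} treat the $p$-Laplace system.

Bul\'{\i}\v{c}ek, Diening \& Schwarzacher \cite{BDS} took another route. For $p=2$ and laws that are linear at infinity, they solved \eqref{system} for $f\in L^q$ and all $q>1$. Bul\'{\i}\v{c}ek, Burczak \& Schwarzacher \cite{BBS} did so for \eqref{stokes}, and their paper is our starting point. For general monotone systems, Bul\'{\i}\v{c}ek \& Schwarzacher \cite{BS} obtained existence when $q$ is close to $p'$, with the admissible distance depending on $\Sc$. Existence for the remaining exponents is part of question $(\mathcal Q)$ in \cite{BDS}, where it is suggested that a general theory might be impossible.

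The known counterexamples concern regularity, uniqueness or estimates. Serrin \cite{Ser}, Colombo \& Tione \cite{CT} and Johansson \cite{Joh} construct solutions of infinite energy. \v{S}ver\'ak \& Yan \cite{SY} construct singular minimizers. Schikorra \cite{Sch} and Schikorra \& Vincent \cite{SV} disprove Calder\'on--Zygmund estimates for small exponents. The failure of an estimate does not rule out solutions: they may be less integrable than the data, or may not arise by approximation. To our knowledge, it was not known whether a smooth autonomous elliptic system with $p>2-1/n$ can be unsolvable for $L^1$ data.

\subsection{Main results}
Let $X$ be the space of symmetric trace-free matrices for \eqref{stokes}, and $X=\R^{n\times n}$ for \eqref{system}. All our laws satisfy the following.

\begin{assumption}\label{ass}
$\Sc=W'$ with $W\in C^\infty(X)$, $\Sc(0)=0$, and for some $c_0,c_1>0$
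\[
c_0(1+|\xi|)^{p-2}|\eta|^2\le W''(\xi)\eta\cdot\eta\le c_1(1+|\xi|)^{p-2}|\eta|^2\qquad(\xi,\eta\in X).
\]
\end{assumption}

A \emph{solution} always means a distributional solution in $W^{1,1}_{\rm loc}$, see Definition~\ref{def:sol}.

\begin{theorem}\label{th:stokes}
Let $n\ge2$ and $n/2<\beta<n$. There are a law $\Sc$ satisfying Assumption~\ref{ass} with $p=2$ and a matrix $Q\in X$ with the following properties.
\begin{itemize}
\item[(i)] For $g=\dv(|x|^{-\beta}Q)$, system \eqref{stokes} has no solution in any neighbourhood of the origin.
\item[(ii)] If $\beta\le n-1$, the same holds for every point force $g=\mathbf b\,\delta_0$, $\mathbf b\neq0$.
\item[(iii)] Let $\Omega$ be bounded and $1\le q<n/\beta$. Those $f\in L^q(\Omega)$ for which \eqref{stokes} with $g=-\dv f$ has a solution on some non-empty open subset of $\Omega$ form a meagre set. The same holds for $g\in L^m(\Omega)$ if $1\le m<n/(\beta+1)$.
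\end{itemize}
\end{theorem}

As $\beta\downarrow n/2$, we reach every $q<2$ and every $m<2n/(n+2)$. At $q=2$, and at $m=2n/(n+2)$ if $n\ge3$, solutions exist. Thus the theorem is optimal, and linearity at infinity cannot be dropped from the existence theorem of \cite{BBS}. In three dimensions we obtain a fluid without a Stokeslet.

\begin{theorem}\label{th:system}
Let $3/2\le p\le n$ and $n/p'<\beta<n\min\{1,p-1\}$. There is a law satisfying Assumption~\ref{ass}, with $W(R\xi R^T)=W(\xi)$ for all $R\in O(n)$, such that the following holds.
\begin{itemize}
\item[(i)] Let $g=\nabla\sum_jc_j|x-x_j|^{-\beta}$, with points $x_j\in\R^n$ and a finite or summable sequence $c_j>0$. Then \eqref{system} has no solution in any neighbourhood of any $x_j$.
\item[(ii)] If $\beta\le n-1$ and $g=\mathbf b\,\delta_0$, $\mathbf b\ne0$, then \eqref{system} has no solution in any neighbourhood of the origin.
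\end{itemize}
\end{theorem}

Take the $x_j$ dense and $\beta$ close to $n/p'$. We get nowhere solvable systems with $f\in L^q_{\rm loc}$ for any given $q<p'$, and with $g\in L^m_{\rm loc}$ for any given $1\le m<(p^*)'$ if $p<n$. For $p\ge n$, all measures are covered by \cite{BS}. Hence, for $p\ge3/2$, \emph{all monotone systems with $p$-growth are solvable for all finite measures if and only if $p\ge n$.}

The fluid of Theorem~\ref{th:stokes} is anisotropic. A different argument gives non-existence for a fluid with a scalar viscosity, in the solution classes used in \cite{BBS}.

\begin{theorem}\label{th:visc}
Let $\Omega$ be a bounded $C^1$ domain and $1<q<2$. There are a law $\Sc(\xi)=\nu(|\xi|)\xi$ satisfying Assumption~\ref{ass} with $p=2$ and $f\in L^q(\Omega)$ such that \eqref{stokes} with $g=-\dv f$ has no solution in $\bigcup_{s>1}W^{1,s}_0(\Omega)$.
\end{theorem}

The idea behind the first two theorems is as follows. Given a convex cone $P$, we make the material very stiff outside $-P$. Up to small errors, its stress then lies in the dual cone $P^*$, and its strain in $-P$. A singular strain field with values in $P$ is a test function that limits the concentration of the stress. A singular stress field with values in $P^*$ limits the concentration of the strain. If both fields exist, the material cannot balance a forcing that is too concentrated. Pucci's extremal operators \cite{Puc} show a similar one-sided behaviour in non-divergence form, and they suggested this approach.

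\subsection{Main technical results}
For \eqref{system} the two fields can be taken radial. Incompressibility prevents this for \eqref{stokes}. For a symmetric trace-free $Q$ with $|Q|=1$, put
\[
P_\tau=\{\xi\in X:\ Q\cdot\xi\ge\tau|\xi|\},\qquad\text{so that}\quad P_\tau^*=P_{\sqrt{1-\tau^2}}\quad(0<\tau<1).
\]
In the next two theorems, a \emph{strain} generalizes the symmetric gradient of a solenoidal field, and a \emph{stress} the trace-free part of a symmetric divergence-free field. Both may be measures; see Section~\ref{ss:def}.

\begin{theorem}[Liouville theorem for dual cones]\label{th:liou}
Let $\beta\in(n/2,n)\setminus\mathbb Z$ and $0<\tau<1$. Let $E$ be a strain with values in $P_\tau$ and $\Sigma$ a stress with values in $P_\tau^*$, both homogeneous of degree $-\beta$. Then $E=0$ or $\Sigma=0$.
\end{theorem}

\begin{theorem}[Singular fields in dual cones]\label{th:cone}
Let $\gamma\in(0,n/2)\setminus\mathbb Z$ and let $Q$ have simple eigenvalues. For some $\tau\in(0,1)$ there are a strain with values in $\inn P_\tau$ and a stress with values in $\inn P_\tau^*$, both homogeneous of degree $-\gamma$ and smooth outside the origin.
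\end{theorem}

\subsection{Further research}
Our results do not concern the power law $|\xi|^{p-2}\xi$ itself. We also do not know whether a frame-indifferent fluid with quadratic growth can be unsolvable for a point force. Finally, it would be useful to find a structure condition for \eqref{stokes}, weaker than linearity at infinity, that ensures solvability for all measures.

\section{Preliminaries}
\subsection{Structure of the paper}
This section fixes the notation and constructs the laws. Section~\ref{s:est} proves weighted estimates for fields close to a cone. Section~\ref{s:tech} proves Theorems~\ref{th:liou} and~\ref{th:cone}, and Section~\ref{s:main} proves the main results.

\subsection{Basic notation and definitions}\label{ss:def}
We write $B_r=B_r(0)$, $\Sp=\partial B_1$ and
\[
w_r(x)=(r+|x|)^{-1}.
\]
The divergence of a matrix field acts on rows. We fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$.

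\subsubsection{A notion of solution}
In case (S), corresponding to \eqref{stokes}, we put $Dv=\e(v)$ and call solenoidal fields \emph{admissible}. In case (E), corresponding to \eqref{system}, we put $Dv=\nabla v$, and all fields are admissible.

\begin{definition}\label{def:sol}
A solution on an open set $U$ is an admissible $v\in W^{1,1}_{\rm loc}(U)$ with $\Sc(Dv)\in L^1_{\rm loc}(U)$ such that $\int\Sc(Dv)\cdot D\psi=\langle g,\psi\rangle$ for all admissible $\psi\in C_c^\infty(U)$.
\end{definition}

The pressure may thus be any distribution. If $v$ is a solution, then $R^{-1}v(x_0+Rx)$ is a solution for the same law with forcing $Rg(x_0+Rx)$.

\subsubsection{Strains and stresses}
Let $\Ec$ be the space of all $D\psi$ with admissible $\psi\in C_c^\infty(\R^n)$. In case (E), let $\Tc$ be the space of divergence-free $C_c^\infty$ matrix fields. In case (S), let $\Tc$ consist of the trace-free parts of symmetric divergence-free $C_c^\infty$ matrix fields.

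An $X$-valued Radon measure on $U$ is a \emph{strain} if it annihilates all elements of $\Tc$ supported in $U$. It is a \emph{stress} if it annihilates $D\psi$ for all admissible $\psi\in C^\infty_c(U)$. On a ball, $Dv$ is a strain for every admissible $v\in W^{1,1}_{\rm loc}$. In case (E), all strains are gradients.

A measure $Z$ is \emph{homogeneous of degree} $-a$, $0<a<n$, if $dZ=r^{n-1-a}\,dr\,dZ_0$ in polar coordinates, with a finite measure $Z_0$ on $\Sp$. Then
\begin{equation}\label{mellin}
\int\zeta\cdot dZ=\int_\Sp\zeta^{[n-a]}\cdot dZ_0,\qquad\text{where}\quad\zeta^{[\gamma]}(x)=\int_0^\infty\zeta(rx)\,r^{\gamma-1}\,dr.
\end{equation}
We call $Z$ \emph{regular} if it is a smooth function outside the origin.

\subsubsection{Cones and barriers}
A cone $K\subset X$ is \emph{proper} if it is closed and convex, has interior points and contains no line. Its dual is $K^*=\{\eta:\eta\cdot\xi\ge0\ \forall\xi\in K\}$. For $\eta\in\inn K^*$,
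\begin{equation}\label{pointed}
c|\xi|\le\eta\cdot\xi+C\dist(\xi,K)\qquad(\xi\in X).
\end{equation}

\begin{definition}\label{def:bar}
An \emph{$\Ec$-barrier of order $a\in(0,n)$ in $K$} is a family $\zeta_r\in\Ec$, $0<r\le1$, supported in $B_2$, such that, with $c,C>0$ independent of $r$,
\[
|\zeta_r|\le Cw_r^a\ \text{ in }B_2,\qquad\eta\cdot\zeta_r\ge c|\eta|w_r^a\ \text{ in }B_1\text{ for all }\eta\in K^*.
\]
A $\Tc$-barrier is defined in the same way, with $\zeta_r\in\Tc$.
\end{definition}

\subsection{An algebraic lemma}
Let $P$ be a proper cone, and let $\xi^+$ be the nearest point to $\xi$ in $P^*$. Then $|\xi^+|=\dist(-\xi,P)$. The map $\xi\mapsto\xi^+$ is monotone and $1$-Lipschitz, and it is the gradient of $\frac12|\xi^+|^2$. Fix a smooth probability density $\phi$ on $X$ supported in $P\cap\{|y|\le1\}$. For $M\ge1$ put
\begin{equation}\label{law}
h(\xi)=\Big(1+|\xi|^2+M\int_X|(\xi-y)^+|^2\phi(y)\,dy\Big)^{1/2},\qquad W=\frac{h^p}{p},\qquad\Sc=W'.
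\end{equation}

\begin{lemma}\label{l:alg}
The law \eqref{law} satisfies Assumption~\ref{ass}. For every $\delta>0$, with constants independent of $M$,
\begin{align}
|\xi^+|^{p-1}&\le CM^{-\frac{p-1}2}|\Sc(\xi)|+C,\label{alg1}\\
\dist(\Sc(\xi),P^*)&\le\delta|\Sc(\xi)|+C_\delta(1+|\xi|^{p-1}).\label{alg2}
\end{align}
For $p=2$ we have $\dist(\Sc(\xi),P^*)\le|\xi|$.
\end{lemma}

\begin{proof}
The function $h$ is smooth and comparable to $1+|\xi|$. It is convex, being an $L^2$ norm of non-negative convex functions. Moreover,
\[
I\le\tfrac12(h^2)''=hh''+h'\otimes h'\le(1+M)I,\qquad W''=h^{p-2}\big(hh''+(p-1)h'\otimes h'\big).
\]
This gives the bounds on $W''$. Since $(-y)^+=0$ for $y\in P$, we have $h(0)=1=\min h$, so $\Sc(0)=0$.

Convexity gives $h'\cdot\xi\ge h-1$, and $|\xi|\le h$. Hence $|\Sc|\ge h^{p-2}(h-1)$, and therefore
\begin{equation}\label{alg3}
h^{p-1}\le2|\Sc|+2^{p-1}.
\end{equation}
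As $h\ge\sqrt M(|\xi^+|-1)$, this yields \eqref{alg1}. Finally,
\[
\Sc(\xi)=h^{p-2}\Big(\xi+M\int_X(\xi-y)^+\phi(y)\,dy\Big),
\]
and the integral lies in $P^*$. Thus $\dist(\Sc,P^*)\le h^{p-2}|\xi|$. For $p\le2$ this is at most $|\xi|^{p-1}$. For $p>2$ use Young's inequality and \eqref{alg3}.
\end{proof}

\subsection{Potentials}
In case (S), define for $X$-valued $\Phi$
\[
\V\Phi=2(\Delta\dv\Phi-\nabla\dv\dv\Phi),\qquad\A\Phi=\e(\V\Phi),\qquad\B\Phi=\Delta^2\Phi-\A\Phi.
\]
The field $\V\Phi$ is solenoidal, so $\dv\A\Phi=\frac12\Delta\V\Phi$ and $\dv\B\Phi=\nabla\Delta\dv\dv\Phi$. Hence $\A$ maps $C_c^\infty$ into $\Ec$, and $\B$ maps $C_c^\infty$ into $\Tc$. Both operators are formally self-adjoint, because
\[
\int\A\Phi\cdot\Psi=2\int\nabla\dv\Phi\cdot\nabla\dv\Psi-2\int\dv\dv\Phi\,\dv\dv\Psi.
\]

\begin{lemma}\label{l:pot}
Let $Z$ be a regular homogeneous strain, respectively stress, of degree $-a\notin\mathbb Z$. Then $Z=\A\Phi$, respectively $Z=\B\Phi$, with $\Phi$ homogeneous of degree $4-a$ and smooth outside the origin.
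\end{lemma}

\begin{proof}
The operator $\Delta_\Sp+\lambda(\lambda+n-2)$ is invertible on $C^\infty(\Sp)$ for $\lambda\notin\mathbb Z$. So $\Delta^2\Phi=Z$ has a solution of the stated form. The equation holds on $\R^n$, since $\Phi\in W^{4,1}_{\rm loc}$. If $Z$ is a strain, then $\Delta^2\B\Phi=\B Z=0$. Thus $\B\Phi$ is smooth on $\R^n$ and homogeneous of negative degree, so it vanishes and $Z=\A\Phi$. For stresses, exchange $\A$ and $\B$.
\end{proof}

\section{Weighted estimates}\label{s:est}
The following simple estimate is all that Theorem~\ref{th:stokes} needs from this section.

\begin{lemma}\label{l:bar}
Let $(\zeta_r)$ be a barrier of order $a$ in $K^*$. For all $z\in L^1(B_2;X)$ and $0<r\le1$,
\[
c\int_{B_1}|z|w_r^a\le\int_{B_2}z\cdot\zeta_r+C\int_{B_1}\dist(z,K)w_r^a+C\int_{B_2}|z|.
\]
\end{lemma}

\begin{proof}
Apply Definition~\ref{def:bar} to the nearest point to $z(x)$ in $K$. This gives $z\cdot\zeta_r\ge(c|z|-C\dist(z,K))w_r^a$ in $B_1$. Outside $B_1$ we have $|\zeta_r|\le C$.
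\end{proof}

For $p\ne2$ we need a version with higher powers. Unweighted estimates for fields in cones are studied by Guerra, Rai\c{t}\u{a} \& Schrecker \cite{GRS} and by Arroyo-Rabasa et al.\ \cite{ADHRS}.

\begin{theorem}\label{th:est}
In case (E), let $K$ be a proper cone such that $K^*$ contains a $\Tc$-barrier of order $a$. Suppose that for some $k>1$
\begin{equation}\label{coerc}
\|z\|_{L^k(\R^n)}\le C\|\dist(z,K)\|_{L^k(\R^n)}
\end{equation}
for all bounded, compactly supported strains $z$. Let $1<s\le k$ and $0<b<n-s(n-a)$. Then all strains $z\in L^s(B_2)$ satisfy
\begin{equation}\label{west}
\int_{B_1}|z|^sw_r^b\le C\int_{B_1}\dist(z,K)^sw_r^b+C\int_{B_2}|z|^s\qquad(0<r\le1).
\end{equation}
The same holds with stresses in place of strains and $\Ec$ in place of $\Tc$.
\end{theorem}

\begin{proof}
Write $d=\dist(z,K)$.

\emph{Step 1. Inequality \eqref{coerc} holds with $s$ in place of $k$.} We prove it for compactly supported $z\in L^s$, by a variant of the truncation method of Lewis \cite{Lew} that respects convexity. After mollifying, we may assume that $z\ne0$ is smooth and that $s<k$. Let $\Mx$ be the centred maximal operator. For $\lambda>0$, let $\rho$ be the distance to $\{\Mx z\le\lambda\}$, and put
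\[
F_y(x)=x+\delta\rho(x)y\quad(y\in B_1),\qquad\langle u\rangle=\fint_{B_1}u\circ F_y\,dy,
\]
with $\delta\in(0,1/2)$ to be fixed. Let $z_\lambda$ be the average over $y$ of $(z\circ F_y)\nabla F_y$ for strains, and of $(z\circ F_y)\cof\nabla F_y$ for stresses. By the chain rule or the Piola identity, $z_\lambda$ is a bounded, compactly supported field of the same type as $z$. Moreover $|z_\lambda-\langle z\rangle|\le C\delta\langle|z|\rangle$. Convexity of $K$ and \eqref{pointed} give
\[
\dist(z_\lambda,K)\le\langle d\rangle+C\delta\langle|z|\rangle,\qquad\langle|z|\rangle\le C\big(|z_\lambda|+\langle d\rangle+\delta\langle|z|\rangle\big).
\]
Apply \eqref{coerc} to $z_\lambda$ and fix $\delta$ small. We obtain $\|\langle|z|\rangle\|_k\le C\|\langle d\rangle\|_k$.

Where $\rho=0$ we have $\langle|z|\rangle=|z|\le\lambda$. Elsewhere, $B_{\delta\rho(x)}(x)\subset B_{2\rho(x)}(x')$ for a point $x'$ with $\Mx z(x')\le\lambda$. So $\langle d\rangle\le\langle|z|\rangle\le(2/\delta)^n\lambda$ everywhere. Also $\langle d\rangle\le\Mx d$. Therefore
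\[
\int_{\{\Mx z\le\lambda\}}|z|^k\le C\int\min\{\Mx d,\lambda\}^k.
\]
Multiply by $\lambda^{s-k-1}$ and integrate in $\lambda$ to get $\int|z|^k(\Mx z)^{s-k}\le C\int(\Mx d)^s$. By H\"older's inequality,
\[
\int|z|^s\le\Big(\int|z|^k(\Mx z)^{s-k}\Big)^{s/k}\Big(\int(\Mx z)^s\Big)^{1-s/k}.
\]
The maximal theorem now gives $\|z\|_s\le C\|d\|_s$.

\emph{Step 2. Localization.} Let $z$ be given on $B_1$ and let $\chi_0=\chi(2\,\cdot)$. If $z=\nabla u$ with $\int_{B_1}u=0$, put $\tilde z=\nabla(\chi_0u)$. If $z$ is a stress, put $\tilde z=\chi_0z-\operatorname{Bog}(z\nabla\chi_0)$. Here $\operatorname{Bog}$ is Bogovski\u{\i}'s right inverse of the divergence with zero boundary values on $B_1$; its kernel is bounded by $C|x-y|^{1-n}$ \cite[Section III.3]{Gal}. In both cases $\tilde z$ is a compactly supported field of the same type as $z$, and
\[
|\tilde z-\chi_0z|(x)\le C\int_{B_1}|z(y)||x-y|^{1-n}\,dy.
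\]
Split the kernel into a part that is small in $L^1$ and a bounded part. Step 1 then gives, for every $\epsilon>0$,
\begin{equation}\label{cacc}
\|z\|_{L^s(B_{1/2})}\le\epsilon\|z\|_{L^s(B_1)}+C\|d\|_{L^s(B_1)}+C_\epsilon\|z\|_{L^1(B_1)}.
\end{equation}

\emph{Step 3. Summation.} Put $r_j=2^{-j}$, $\vartheta=(n-b)/s$, $\kappa=\vartheta-(n-a)>0$ and
\[
U_j=r_j^\vartheta\Big(\fint_{B_{r_j}}|z|^s\Big)^{1/s},\qquad V_j=r_j^\vartheta\Big(\fint_{B_{r_j}}d^s\Big)^{1/s}.
\]
Since $z$ annihilates the barrier, Lemma~\ref{l:bar} with $r=r_j$ gives
\[
r_j^{n-a}\fint_{B_{r_j}}|z|\le C\sum_{i=0}^jr_i^{n-a}\fint_{B_{r_i}}d+C\|z\|_{L^1(B_2)}.
\]
Insert this in \eqref{cacc}, rescaled to $B_{r_j}$. For small $\epsilon$,
\[
U_{j+1}\le\tfrac12U_j+C\sum_{i=0}^j2^{-\kappa(j-i)}V_i+C2^{-\kappa j}\|z\|_{L^1(B_2)}.
\]
Young's inequality for sequences yields $\sum_{j\le J}U_j^s\le C\sum_{j\le J}V_j^s+C\|z\|^s_{L^s(B_2)}$ for all $J$. This is \eqref{west}, because $\sum_{j\le J}r_j^{-b}1_{B_{r_j}}$ is comparable to $w_{r_J}^b$ on $B_1$.
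\end{proof}

\section{Proofs of the technical results}\label{s:tech}
This section concerns case (S). For $E\in L^1_{\rm loc}(\R^n;X)$ put
\[
m_L(x)=\int_{B_L(x)}|E|,\qquad d_L(x)=m_L(x)-\Big|\int_{B_L(x)}E\Big|.
\]

\subsection{Strains with almost constant direction}
Such strains concentrate at most as much as a jump across a hyperplane.

\begin{lemma}\label{l:conc}
If $E=\e(u)$ with $u\in W^{1,1}_{\rm loc}(\R^n)$, then for $L\ge2$
\[
m_1\le C(n)\big(L^{1-n}m_L+L^{n-1}d_L\big).
\]
\end{lemma}

\begin{proof}
We work at $x=0$. Choose a unit matrix $G\in X$ with $G\cdot\int_{B_L}E=|\int_{B_L}E|$. The field
\[
T(x)=|x|^{-n-3}(Gx\cdot x)\,x\otimes x
\]
is homogeneous of degree $1-n$ and divergence-free outside the origin. Since it is even, it is divergence-free on $\R^n$. Also $T\cdot G=|x|^{-n-3}(Gx\cdot x)^2\ge0$. Hence $T_1=T*1_{B_2}$ is symmetric and divergence-free, $|T_1|\le C(1+|x|)^{1-n}$, and $T_1\cdot G\ge c(n)1_{B_1}$.

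By the Korn--Poincar\'e inequality \cite[Chapter II]{Tem}, we may subtract a rigid motion from $u$ so that $\int_{B_L}|u|\le CLm_L$. With $\chi_L=\chi(2\,\cdot/L)$,
\[
cm_1-C\int_{B_L}\big|E-|E|G\big|\le\int\chi_LT_1\cdot E=-\int T_1\cdot(u\otimes\nabla\chi_L)\le CL^{1-n}m_L.
\]
Now $|E-|E|G|^2=2|E|(|E|-G\cdot E)$. So the integral on the left is at most $(2m_Ld_L)^{1/2}\le L^{1-n}m_L+L^{n-1}d_L$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:liou}}
Suppose that $E\ne0$ and $\Sigma\ne0$. Both measures may concentrate on the same rays, so we first regularize $E$ in the angular variable. Constants may depend on $n,\beta,\tau$, but not on $\delta$ unless indicated.

\subsubsection{Step 1. Averaging over rotations}
Let $0<\delta\le\tau/16$. Take a smooth probability density $\eta_\delta\le C\delta^{-n(n-1)/2}$ on $SO(n)$, supported where $\|R-I\|\le\delta$ in the operator norm. Let $E^\delta$ be the $\eta_\delta$-average of the rotated strains $RE(R^Tx)R^T$, and let $\mu^\delta$ be the average of their total variations. Then $E^\delta$ is a regular homogeneous strain of degree $-\beta$. As $|R\xi R^T-\xi|\le2\delta|\xi|$,
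\begin{equation}\label{rot}
(\tau-2\delta)\mu^\delta\le Q\cdot E^\delta\le|E^\delta|\le\mu^\delta.
\end{equation}
Let $\mathcal C(\theta,t)=\{\theta'\in\Sp:|\theta'-\theta|\le t\}$. The fibres of $R\mapsto R\theta'$ are cosets of $SO(n-1)$. So the distribution of $R\theta'$ has density at most $C\delta^{1-n}$, and it is supported in $\mathcal C(\theta',\delta)$. Consequently, for $\theta\in\Sp$,
\begin{equation}\label{caps}
\mu^\delta(\theta)\le C\delta^{1-n}|E_0|(\mathcal C(\theta,\delta)),\qquad\int_{\mathcal C(\theta,4\delta)}\mu^\delta\ge|E_0|(\mathcal C(\theta,3\delta)).
\end{equation}
From now on $m_L$ and $d_L$ refer to $E^\delta$. By Lemma~\ref{l:pot}, Lemma~\ref{l:conc} applies to them. Since $\beta>n/2\ge1$, we can fix $\kappa$ with
\[
\max\{0,\,n+1-2\beta\}<\kappa<\min\{1,\,n-\beta\}.
\]
For $a\in\{0,\kappa\}$ define
\[
N_a=\int m_1|x|^{-a}\,d|\Sigma|,\qquad D_a=\int d_1|x|^{-a}\,d|\Sigma|.
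\]
These integrals are finite, because $m_1\le C_\delta(1+|x|)^{-\beta}$. Also $N_\kappa>0$. We shall prove
\begin{equation}\label{three}
N_\kappa\le CD_0,\qquad D_0\le C\delta N_0,\qquad N_0\le C\delta^{-\kappa}N_\kappa.
\end{equation}
Together they give $N_\kappa\le C\delta^{1-\kappa}N_\kappa$, a contradiction for small $\delta$.

\subsubsection{Step 2. The first inequality}
By homogeneity, $m_L(x)=L^{n-\beta}m_1(x/L)$, and likewise for $d_L$. Integrating Lemma~\ref{l:conc} against $|x|^{-\kappa}d|\Sigma|$ gives
\[
N_\kappa\le CL^{n+1-2\beta-\kappa}N_\kappa+C_LD_\kappa.
\]
The exponent of $L$ is negative, so $N_\kappa\le CD_\kappa$. On $B_{1/2}$ we have $m_{1/2}(0)\le m_1\le3^{n-\beta}m_{1/2}(0)$. Hence, for $0<t<1/2$,
\[
D_\kappa\le t^{-\kappa}D_0+\int_{B_t}m_1|x|^{-\kappa}\,d|\Sigma|\le t^{-\kappa}D_0+Ct^{n-\beta-\kappa}N_\kappa.
\]
A small $t$ gives $N_\kappa\le CD_0$.

\subsubsection{Step 3. The second inequality}
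Write $E^\delta=\A\Phi$ as in Lemma~\ref{l:pot}, and let $\phi\in C_c^\infty(\R^n)$. The fields $\A(\chi(\cdot/R)\,\Phi*\phi)$ belong to $\Ec$ and equal $E^\delta*\phi$ on $B_R$. Uniformly in $R\ge1$, they are bounded by $C_{\delta,\phi}(1+|x|)^{-\beta}$, which is $|\Sigma|$-integrable since $2\beta>n$. Thus $\int(E^\delta*\phi)\cdot d\Sigma=0$. Letting $\phi$ increase to $1_{B_1}$, we obtain by dominated convergence
\begin{equation}\label{orth}
\int\bar E\cdot d\Sigma=0,\qquad\bar E=E^\delta*1_{B_1}.
\end{equation}
By \eqref{rot}, $Q\cdot\bar E-\tau|\bar E|\ge\tau d_1-2\delta m_1$. For a unit matrix $\sigma\in P_\tau^*$, the triangle inequality then shows that
\[
\bar E+\frac{2\delta m_1}{1-\tau}Q-\frac{\tau d_1}2\sigma\in P_\tau,\qquad\text{whence}\quad\sigma\cdot\bar E\ge\frac\tau2d_1-\frac{2\delta}{1-\tau}m_1.
\]
Take $\sigma=d\Sigma/d|\Sigma|$ and use \eqref{orth}. This gives $D_0\le C\delta N_0$.

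\subsubsection{Step 4. The third inequality}
Put $H(\theta)=\delta^{1-n}|E_0|(\mathcal C(\theta,3\delta))$. For $r\ge1/\delta$, the directions of all points of $B_1(r\theta)$ lie in $\mathcal C(\theta,2\delta)$. So \eqref{caps} gives
\[
m_1(r\theta)\le Cr^{-\beta}H(\theta).
\]
For $1/(16\delta)\le r\le1/(8\delta)$, the ball $B_1(r\theta)$ contains all $r'\theta'$ with $r\le r'<r+\frac12$ and $\theta'\in\mathcal C(\theta,4\delta)$. So \eqref{rot} and \eqref{caps} give
\[
m_1(r\theta)\ge cr^{n-1-\beta}\delta^{n-1}H(\theta)\ge cr^{-\beta}H(\theta).
\]
Integrating both bounds in polar coordinates, we find
\[
\int_{\{|x|\ge1/\delta\}}m_1\,d|\Sigma|\le C\delta^{2\beta-n}\int_\Sp H\,d|\Sigma_0|\le C\int_{B_{1/\delta}}m_1\,d|\Sigma|.
\]
The last integral is at most $\delta^{-\kappa}N_\kappa$. This completes \eqref{three} and the proof.\qed

\subsection{Proof of Theorem~\ref{th:cone}}
Put $\beta=n-\gamma$. Let $I_E$ be the set of $\tau\in(0,1)$ for which there is a non-zero homogeneous strain of degree $-\beta$ with values in $P_\tau$. Define $I_\Sigma$ in the same way, with stresses and $P_\tau^*$. By Theorem~\ref{th:liou}, these sets are disjoint.

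Normalize such measures by $Q\cdot Z_0(\Sp)=1$. Weak$^*$ compactness and \eqref{mellin} show that both sets are closed in $(0,1)$. If $I_E=(0,1)$, the limit $\tau\to1$ gives a strain $\rho Q$, where $\rho\ge0$ is a non-zero homogeneous measure of degree $-\beta$. If $I_\Sigma=(0,1)$, the limit $\tau\to0$ gives a stress of this form. We exclude both.

\subsubsection{Step 1. No strain has the form $\rho Q$}
Average it over rotations as above. Then \eqref{rot} holds with $\tau=1$, so $d_L\le2\delta m_L$. Lemma~\ref{l:conc} gives
\[
0<m_1(0)\le C\big(L^{1-\beta}+\delta L^{2n-1-\beta}\big)m_1(0).
\]
Since $\beta>1$, this is false for large $L$ and small $\delta$.

\subsubsection{Step 2. No stress has the form $\rho Q$}
Use an orthonormal eigenbasis $(e_i)$ of $Q$, with eigenvalues $\lambda_i$. Testing with $\partial_j\phi\,e_i-\partial_i\phi\,e_j$ gives $(\lambda_i-\lambda_j)\partial_i\partial_j\rho=0$. So a mollification $\tilde\rho$ of $\rho$ is a sum of functions of one coordinate each. Since $\tilde\rho\ge0$, adding constants makes all summands non-negative, and one of them is non-zero. Then $\int_{B_R}\tilde\rho\ge cR^{n-1}$ for large $R$. This contradicts $\rho(B_R)=CR^{n-\beta}$.

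\subsubsection{Step 3. Separation}
Thus $I_E$ and $I_\Sigma$ are disjoint, closed, proper subsets of $(0,1)$. By connectedness there is $\tau\notin I_E\cup I_\Sigma$.

For $\zeta\in\Ec$, the field $\zeta^{[\gamma]}$ is a regular homogeneous strain of degree $-\gamma$, as the integral defining it converges in $L^1_{\rm loc}$. Suppose that none of these fields takes all its values in $\inn P_\tau$. Their restrictions to $\Sp$ then form a subspace of $C(\Sp;X)$ that misses the open convex cone $C(\Sp;\inn P_\tau)$. The Hahn--Banach theorem gives a non-zero measure $Z_0$ with values in $P_\tau^*$ that annihilates this subspace. By \eqref{mellin}, its homogeneous extension of degree $-\beta$ is a stress. This contradicts $\tau\notin I_\Sigma$. The required stress is obtained in the same way from $\Tc$ and $\tau\notin I_E$.\qed

\section{Proofs of main results}\label{s:main}
In the next two subsections, $c$ and $C$ are independent of $M$, $r$ and the solution. The constants $C_v$ may depend on everything except $r$. After rescaling, we assume that solutions are defined near $\overline{B_2}$, and we write $\xi=Dv$ and $\sigma=\Sc(\xi)$.

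If $g=\mathbf b\,\delta_0$, test with $\psi(x/R)$, where $\psi\in C_c^\infty(B_1)$ is admissible and $\psi(0)=\mathbf b$. This gives the balance of forces
\begin{equation}\label{force}
\liminf_{R\to0}\frac1R\int_{B_R}|\sigma|>0.
\end{equation}

\subsection{Proof of Theorem~\ref{th:stokes}}
\subsubsection{Step 1. Barriers}
Fix a non-integer $\gamma\in[n-\beta,n/2)$. Take $Q$ and $P=P_\tau$ as in Theorem~\ref{th:cone}. Its strain $E=\A\Phi$ satisfies $\eta\cdot E\ge c|\eta||x|^{-\gamma}$ for $\eta\in P^*$. Let $\phi_r$ be a standard mollifier supported in $B_{r/2}$, and put $\zeta_r=\A(\chi\,\Phi*\phi_r)$.

On $B_1$ we have $\zeta_r=E*\phi_r$, and $|\cdot|^{-\gamma}*\phi_r$ is comparable to $w_r^\gamma$. Outside $B_1$ the $\zeta_r$ are uniformly bounded. So $(\zeta_r)$ is an $\Ec$-barrier of order $\gamma$ in $P$. Taking even parts, we may assume that $\zeta_r=\e(\varphi_r)$ with $\varphi_r\in C_c^\infty(B_2)$ solenoidal and odd. In the same way we get a $\Tc$-barrier of order $\gamma$ in $P^*$.

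\subsubsection{Step 2. A necessary condition for solvability}
Let $\Sc$ be given by \eqref{law} with $p=2$, and let $v$ be a solution. Apply Lemma~\ref{l:bar} to $\sigma$ with the first barrier, and to the strain $-\xi$ with the second. By Lemma~\ref{l:alg},
\begin{align*}
c\int_{B_1}|\sigma|w_r^\gamma&\le\langle g,\varphi_r\rangle+C\int_{B_1}|\xi|w_r^\gamma+C_v,\\
\int_{B_1}|\xi|w_r^\gamma&\le C\int_{B_1}|\xi^+|w_r^\gamma+C_v\le CM^{-1/2}\int_{B_1}|\sigma|w_r^\gamma+C_v.
\end{align*}
All integrals are finite. Fix $M$ large enough to absorb the last one. Then
\begin{equation}\label{nec}
\frac c2\int_{B_1}|\sigma|w_r^\gamma\le\langle g,\varphi_r\rangle+C_v\qquad(0<r\le1).
\end{equation}

\subsubsection{Step 3. Conclusion}
Let $g_*=\dv(|x|^{-\beta}Q)$. Rescaling only multiplies $g_*$ by a positive constant. Since $Q\in P^*$ and $\beta+\gamma\ge n$,
\begin{equation}\label{bad}
\langle g_*,\varphi_r\rangle\le C-c\int_{B_1}|x|^{-\beta}w_r^\gamma\longrightarrow-\infty\qquad(r\to0).
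\end{equation}
This contradicts \eqref{nec} and proves (i).

For a point force, $\langle g,\varphi_r\rangle=0$ because $\varphi_r$ is odd. Then \eqref{nec} gives $\int_{B_1}|\sigma||x|^{-\gamma}<\infty$. As $\gamma\ge1$, this contradicts \eqref{force} and proves (ii).

For (iii), let $Y$ be either of the two Banach spaces of data. Take a ball $B_{2R}(x_0)\Subset\Omega$ with rational centre and radius, and $j\in\mathbb N$. Consider the set of data with
\[
\langle g,\varphi_r((\cdot-x_0)/R)\rangle\ge-j\qquad\text{for all }r\in(0,1].
\]
It is closed in $Y$. The $\varphi_r$ are bounded in $L^1$, since the $\e(\varphi_r)$ are. So the pairing is bounded for smooth $g$. The forcing $g_*(\cdot-x_0)$ comes from an element of $Y$. By \eqref{bad}, a smooth datum plus any positive multiple of this element lies outside the set. Hence the set is nowhere dense. By \eqref{nec}, these countably many sets contain every datum that admits a solution somewhere.\qed

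\subsection{Proof of Theorem~\ref{th:system}}
Put $s=\max\{1,\frac1{p-1}\}$, $t=(p-1)s$ and $b=n-s\beta>0$, and
\[
(\gamma,\alpha)=(b,n/p')\quad\text{if }p\ge2,\qquad(\gamma,\alpha)=(n/p,b)\quad\text{if }p<2.
\]
The condition $\beta>n/p'$ says that $b<n/p$ in the first case and $b<n/p'$ in the second. So $\gamma+\alpha<n$.

\subsubsection{Step 1. The cone}
With $Y$ ranging over symmetric positive semidefinite matrices, define the compact convex sets
\[
\mathcal G=\{I-Y:\ \tr Y\le\gamma\},\qquad\mathcal H=\{(n-1-\tr Y)I+Y:\ \tr Y\le\alpha\}.
\]
Since $Y\cdot Y'\le\tr Y\tr Y'$,
\begin{equation}\label{pair}
G\cdot H\ge(n-1)(n-\gamma-\alpha)>0\qquad(G\in\mathcal G,\ H\in\mathcal H).
\end{equation}

If $p\ge2$, let $k=\lfloor p\rfloor$ and let $\Theta$ be the sum of the principal $k\times k$ minors. It is a null Lagrangian, so $\int\Theta(z)=0$ for bounded, compactly supported strains. For $\theta\in\Sp$ and $0\le a\le\gamma$ we have $\Theta(I-a\theta\otimes\theta)=\binom nk(1-\frac{ka}n)>0$. Among symmetric matrices, the component of $\{\Theta>0\}$ containing $I$ is convex \cite{Gar}. Hence $\Theta>0$ on $\mathcal G$.

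If $p<2$, let $k=2$ and let $\Theta(z)=(\tr z)^2-(n-1)|z|^2$ be Tartar's form \cite{Tar}. The Fourier transform of a stress has rank at most $n-1$. So $\int\Theta(z)\le0$ for bounded, compactly supported stresses, by Plancherel's theorem. For $0\le a\le\alpha<n/2$,
\[
\Theta\big((n-1-a)I+a\theta\otimes\theta\big)=(n-1)^2(n-2a)>0.
\]
The set $\{\Theta>0,\ \tr z>0\}$ is convex, so $\Theta>0$ on $\mathcal H$.

Let $K$ be the cone generated by the closed $\epsilon$-neighbourhood in $\R^{n\times n}$ of $\mathcal G$ if $p\ge2$, and of $\mathcal H$ if $p<2$. For small $\epsilon$, it is proper and $\Theta>0$ on $K\setminus\{0\}$. By homogeneity and compactness, $|z|^k\le C\Theta(z)+C'\dist(z,K)^k$. Thus \eqref{coerc} holds for strains if $p\ge2$, and for stresses if $p<2$.

Put $P=K$ if $p\ge2$, and $P=K^*$ if $p<2$. By \eqref{pair}, for small $\epsilon$ we have $\mathcal G\subset\inn P$ and $\mathcal H\subset\inn P^*$. In particular, $I$ is interior to both cones. Define $\Sc$ by \eqref{law}, with $\phi$ radial about a small multiple of $I$. Then $W$ is invariant under conjugation by $O(n)$.

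\subsubsection{Step 2. Weighted inequalities}
Let $\psi_r=\chi(x)(r^2+|x|^2)^{-a/2}x$. On $B_1$,
\[
\nabla\psi_r=(r^2+|x|^2)^{-a/2}\Big(I-\frac{a\,x\otimes x}{r^2+|x|^2}\Big).
\]
So $\nabla\psi_r$ is an $\Ec$-barrier of order $a$ in $P$ for $0<a\le\gamma$. Likewise, $(\dv\psi_r)I-(\nabla\psi_r)^T$ is a $\Tc$-barrier of order $a$ in $P^*$ for $0<a\le\alpha$. Such radial fields are familiar from $k$-Hessian equations, compare \cite{GRS}.

We claim that all stresses $z\in L^s(B_2)$ and all strains $\xi\in L^t(B_2)$ satisfy
\begin{align}
\int_{B_1}|z|^sw_r^b&\le C\int_{B_1}\dist(z,P^*)^sw_r^b+C\int_{B_2}|z|^s,\label{w1}\\
\int_{B_1}|\xi|^tw_r^b&\le C\int_{B_1}|\xi^+|^tw_r^b+C\int_{B_2}|\xi|^t.\label{w2}
\end{align}
When the exponent is $1$, this is Lemma~\ref{l:bar}. For $p>2$, apply Theorem~\ref{th:est} to $-\xi$ to get \eqref{w2}; here $t<k$ and $b<n/p=n-t(n-\alpha)$. For $p<2$, apply it to $z$ to get \eqref{w1}; here $s\le2$ and $b<n/p'=n-s(n-\gamma)$.

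\subsubsection{Step 3. Conclusion}
Let $v$ be a solution. Definition~\ref{def:sol} and the growth of $\Sc$ give $\xi\in L^t(B_2)$ and $\sigma\in L^s(B_2)$. In case (i), move $x_j$ to the origin. Then $g=\dv F$, where $F\in L^s(B_2)$ is a multiple of $I$ with $F\ge c'|x|^{-\beta}I$ for some $c'>0$. In case (ii), put $F=0$.

In both cases $\int(\sigma+F)\cdot\nabla\psi=0$ for all odd test fields $\psi$. So the even part $z=(\sigma+F)^{\rm ev}$ is a stress. Let $d=\dist(\sigma,P^*)$. Since $F\in P^*$, convexity and \eqref{pointed} with $\eta=I$ give
\[
\dist(z,P^*)\le d^{\rm ev},\qquad|\sigma|+|F|\le2(|\sigma|+|F|)^{\rm ev}\le C(|z|+d^{\rm ev}).
\]
Use \eqref{w1}, \eqref{alg2}, \eqref{w2} and \eqref{alg1} in turn:
\[
\int_{B_1}(|\sigma|+|F|)^sw_r^b\le C\int_{B_1}d^sw_r^b+C_v\le\big(C\delta^s+C_\delta M^{-t/2}\big)\int_{B_1}|\sigma|^sw_r^b+C_v.
\]
Fix $\delta$ small and then $M$ large. Absorbing and letting $r\to0$, we obtain
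\[
\int_{B_1}(|\sigma|+|F|)^s|x|^{s\beta-n}<\infty.
\]
In case (i) this is false. In case (ii), H\"older's inequality gives $\int_{B_R}|\sigma|=o(R^{n-\beta})$, which contradicts \eqref{force}.\qed

\subsection{Proof of Theorem~\ref{th:visc}}
On some ranges of shear rates the viscosity will oscillate, so that the a priori estimate fails. We show this with a staircase laminate, following Faraco \cite{Far}; see also \cite{CT,Sch,SV}. Between these ranges the fluid will be Newtonian on very long intervals. This forces every solution to be close to energy solutions of truncated problems.

\subsubsection{Step 1. The laws}
Fix $\Lambda>9$ with $9\Lambda^{q-2}<1$. Choose a smooth $\omega:[1,\Lambda]\to[1,\Lambda]$ with $\omega'>0$, $\omega(t)=t$ near both endpoints, and $\omega(\Lambda/2)=2$. For $J\subset\mathbb N$ put $\omega_J(t)=\Lambda^j\omega(\Lambda^{-j}t)$ on $[\Lambda^j,\Lambda^{j+1}]$ for $j\in J$, and $\omega_J(t)=t$ elsewhere. The laws $\Sc_J(\xi)=\omega_J(|\xi|)\xi/|\xi|$ satisfy Assumption~\ref{ass} with $p=2$, uniformly in $J$.

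\subsubsection{Step 2. A staircase}
Let $i<l$, let $J\supset\{i,\dots,l\}$ and let $B$ be a ball. We claim that there are $\xi\in\Ec$ and $\sigma\in\Tc$, with potentials supported in $B$, such that
\begin{equation}\label{stair}
\fint_B|\xi|\ge\Lambda^i,\qquad\fint_B|\Sc_J(\xi)-\sigma|^q\le9\Lambda^{qi}(9\Lambda^{q-2})^{l-i}.
\end{equation}
Let $\Gamma=(e_1\otimes e_2+e_2\otimes e_1)/\sqrt2$, and identify $(a,b)\in\R^2$ with $(\xi,\sigma)=(a\Gamma,b\Gamma)$. A \emph{splitting} replaces an atom of a probability measure by two atoms on a horizontal or vertical line, with the same mass and barycentre. Put $A_j=(-\frac12\Lambda^{j+1},\Lambda^j)$. For $i\le j<l$ we split
\begin{align*}
A_j&\ \text{ into }\ (-\tfrac12\Lambda^{j+1},-2\Lambda^j)\ \text{ and }\ A_j'=(-\tfrac12\Lambda^{j+1},\Lambda^{j+1}),\\
A_j'&\ \text{ into }\ (\Lambda^{j+1},\Lambda^{j+1})\ \text{ and }\ A_{j+1}.
\end{align*}
Each time, the first atom lies on the graph of $\Sc_J$, and the second receives the fraction $3/(\Lambda+2)$ of the mass.

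To start, split $(0,0)$ into $\pm(-\frac12\Lambda^{i+1},0)$, and split these into $\pm A_i$ and the graph points $\pm(-\frac12\Lambda^{i+1},-2\Lambda^i)$. Then use the splittings above and their negatives. All atoms of the final measure have $|a|\ge\frac12\Lambda^{i+1}$. Only $\pm A_l$ lie off the graph. Their total mass is at most $(9\Lambda^{-2})^{l-i}$, and there $|\Sc_J(\xi)-\sigma|=3\Lambda^l$. So the measure satisfies \eqref{stair} with strict inequalities.

It remains to approximate this measure by the distributions of uniformly bounded pairs $(\xi,\sigma)$. For a smooth periodic function $G$, a cutoff $\phi$ and $N\to\infty$, the definitions of $\A$ and $\B$ give
\begin{align*}
\A\big(N^{-4}\phi\,G(Nx_1)\Gamma\big)&=\phi\,G''''(Nx_1)\Gamma+O(N^{-1}),\\
\B\big(N^{-4}\phi\,G(Ny)\Gamma\big)&=\phi\,G''''(Ny)\Gamma+O(N^{-1}),\qquad y=(x_1+x_2)/\sqrt2.
\end{align*}
Let $G''''$ approximate a two-valued function of mean zero. Let $\phi$ approximate the indicator of an open set on which the current pair is close to the atom being split. Adding the first field to $\xi$ realizes a horizontal splitting, and adding the second to $\sigma$ realizes a vertical one. The error is bounded and arbitrarily small in measure. Finitely many such steps prove \eqref{stair}.

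\subsubsection{Step 3. The law and the forcing}
Choose disjoint balls $B^k\Subset\Omega$, $k\ge1$, and put $l_0=0$ and $J_0=\emptyset$. Inductively, take $i_k\ge k(l_{k-1}+1)$ so large that
\[
\Lambda^{i_k}|B^k|\ge k,\qquad\Lambda^{i_k}>\|\xi_j\|_\infty\quad(j<k).
\]
Put $J_k=J_{k-1}\cup\{i_k,\dots,l_k\}$. For large $l_k$, Step 2 gives $\xi_k=\e(u_k)$ and $\sigma_k$ in $B^k$ such that
\[
\|\xi_k\|_1\ge k,\qquad f_k=\Sc_{J_k}(\xi_k)-\sigma_k\quad\text{satisfies}\quad\|f_k\|_q\le\Lambda^{-i_k}.
\]
Define $\Sc=\Sc_J$ with $J=\bigcup_kJ_k$, and $f=\sum_kf_k\in L^q(\Omega)$. The smooth field $v^k=\sum_{j\le k}u_j$ is a solution for the law $\Sc_{J_k}$ and the datum $f^k=\sum_{j\le k}f_j$. Moreover $\|\e(v^k)\|_1\ge k$.

\subsubsection{Step 4. Conclusion}
We use the linear theory \cite{GSS}: for $1<t<\infty$ and $F\in L^t(\Omega)$, system \eqref{stokes} with $\Sc(\xi)=\xi$ and $g=-\dv F$ has a unique solution $y\in W_0^{1,t}(\Omega)$, and $\|\nabla y\|_t\le C\|F\|_t$.

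Suppose that $v\in W_0^{1,s}(\Omega)$, $s>1$, is a solution for $\Sc$ and $f$. Fix $1<t<\min\{s,q\}$. Then $v$ is also a solution for $\Sc_{J_k}$ and $f^k+F_k$, where
\[
F_k=f-f^k+(\Sc_{J_k}-\Sc)(\e(v)).
\]
The two laws agree for $|\xi|\le\Lambda^{i_{k+1}}$. Hence $\|F_k\|_t^t\le C\Lambda^{-ci_{k+1}}$, with $c,C>0$ independent of $k$.

Let $y$ solve the linear problem with datum $F_k$, and put $u=v-y$. The map $\mathcal N(\xi)=\Sc_{J_k}(\xi)-\xi$ is bounded by $\Lambda^{l_k+1}$ and is Lipschitz uniformly in $k$. The field $u$ solves the linear problem with the bounded datum $f^k-\mathcal N(\e(v))$. By uniqueness, $u\in W_0^{1,2}(\Omega)$. It is therefore an energy solution for $\Sc_{J_k}$ and the datum $f^k+\mathcal N(\e(u))-\mathcal N(\e(v))$. Strong monotonicity gives
\[
\|\e(u-v^k)\|_2^2\le C\|\mathcal N(\e(u))-\mathcal N(\e(v))\|_2^2\le C\Lambda^{(2-t)(l_k+1)}\|\e(y)\|_t^t\le C\Lambda^{l_k+1-ci_{k+1}}.
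\]
The right-hand side tends to $0$, since $i_{k+1}\ge(k+1)(l_k+1)$. So $\|\e(v-v^k)\|_1\to0$, which contradicts $\|\e(v^k)\|_1\ge k$.\qed

\end{document}
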